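# Singular G₂-instantons on compact manifolds with holonomy G₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-energy G₂-instanton with a non-removable singularity along a circle, on a closed manifold with holonomy G₂. The singularity persists under every small coclosed perturbation of the G₂-structure. The proof rests on a Fredholm theory in which the singular curve moves, and on a gluing theorem for reflexive sheaves on twisted connected sums.

## 1. Introduction

Let $\phi$ be a G₂-structure on a 7-manifold $Y$, and let $\psi=*\phi$. A connection $A$ is a *G₂-instanton* if $F_A\wedge\psi=0$. Donaldson, Thomas and Segal [DT, DS] proposed to count these. Tian's compactness theorem [Ti] allows limits with non-removable singularities, which he conjectured to have codimension at least six. A basic question is therefore whether instantons singular along curves exist on compact manifolds with holonomy G₂.

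### Previous results

- Smooth instantons were constructed on generalised Kummer manifolds by Walpuski [Wa1]. Sá Earp and Walpuski [SW] proved a gluing theorem on twisted connected sums, with examples in [Wa2, MNS].
- Singular instantons on products $S^1\times V$ come from reflexive sheaves on $V$. This is due to Bando and Siu [BS] for compact $V$, and to Jacob and Walpuski [JW] for asymptotically cylindrical $V$. The latter paper poses the goal of constructing singular G₂-instantons on twisted connected sums.
- Wang computed the indicial roots of this problem [W2]. He showed in [W3] that the usual linearisation does not have closed range. He also showed that deforming the singular curve, within a natural class of vector fields, can repair this only if the transverse cone is the Fubini–Study cone.
- Fredholm theories exist for *isolated* singularities [W1, GW].

To my knowledge, no Fredholm theory or gluing theorem was known for instantons singular along curves, and no compact example with holonomy G₂.

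### New results

Write $(t,z)\in\mathbb R\times\mathbb C^3$ and $r=|z|$, and let $\phi_0,\psi_0$ be the standard forms. Let
$$\mathcal E_0=\mathcal O^3/\mathcal O\cdot(z_1,z_2,z_3).$$
Away from $0$ this is the pullback of $T\mathbb P^2(-1)$. Its quotient metric induces the Fubini–Study $SO(3)$-connection $A_0$. The curvature $F_0$ has 2-form part in $\mathfrak{su}(3)$, and $|F_0|$ is a positive multiple of $r^{-2}$.

Let $\gamma\subset Y$ be a finite union of disjoint circles. An $SO(3)$-connection $A$ over $Y\setminus\gamma$ has **Fubini–Study singularities** if each circle has tubular coordinates $(t,z)$, of class $C^1$ and smooth off $\gamma$, with two properties. First, $\psi\in\mathbb R_+\psi_0$ at the points of $\gamma$. Second, in some gauge and for some $\epsilon\in(0,1]$,
$$|\nabla^k(A-A_0)|\le C_k\,r^{\epsilon-1-k}\qquad(k\ge0).\tag{1}$$
Then $|F_A|\asymp r^{-2}$, so the energy is finite and the singularity is not removable.

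**Theorem A.** *There is a closed simply connected manifold $(Y,\phi)$ with holonomy G₂ which carries an $SO(3)$ G₂-instanton with a Fubini–Study singularity along one smoothly embedded circle. The same holds for every smooth coclosed G₂-structure in a $C^4$-neighbourhood of $\phi$.*

Thus no genericity assumption on the coclosed G₂-structure excludes singular instantons. We do not claim that this instanton is a limit of smooth ones.

For the gluing theorem, recall from [Ko, CHNP] that a building block is a projective threefold $Z$ fibred over $\mathbb P^1$ by anticanonical K3 surfaces, with a chosen smooth fibre. A matching identifies the chosen fibres $\Sigma_\pm\subset Z_\pm$ with a single hyperkähler surface $\Sigma$, in two orthogonal complex structures. It produces closed simply connected manifolds $(Y_T,\phi_T)$, $T\gg1$, with holonomy G₂.

**Theorem B.** *Let $Z_\pm$ be matched building blocks. Let $\mathcal E_\pm$ be rank two reflexive sheaves on them, with singular sets $S_\pm$ disjoint from $\Sigma_\pm$. Assume:*

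1. *Near each point of $S_\pm$, the sheaf $\mathcal E_\pm$ is isomorphic to $\mathcal E_0$.*
2. *The bundles $\mathcal E_\pm|_{\Sigma_\pm}$ are $\mu$-stable, and their anti-self-dual $SO(3)$-connections are isomorphic to a single connection $A_\infty$.*
3. *With $\mathcal H=\ker(d^*_{A_\infty}\oplus d^+_{A_\infty})\cong H^1(\Sigma_\pm,\mathcal End_0\,\mathcal E_\pm)$, the difference of the restriction maps*
$$\operatorname{Ext}^1(\mathcal E_+,\mathcal E_+)\oplus\operatorname{Ext}^1(\mathcal E_-,\mathcal E_-)\to\mathcal H$$
*is injective.*

*Then, for large $T$, every smooth coclosed G₂-structure in a $C^4$-neighbourhood of $\phi_T$ admits a G₂-instanton with Fubini–Study singularities along $|S_+|+|S_-|$ smoothly embedded circles.*

For $S_\pm=\emptyset$ this is the rank two case of [SW]. The analytic core is the next theorem, whose terms are defined in §2.

**Theorem C.** *For a normalised pair $(\phi,A)$ on a closed manifold, the extended linearisation $\mathbb L:\mathcal X\to\mathcal Y$ is Fredholm of index zero. If $A$ is an instanton and $\mathbb L$ is injective, then every smooth coclosed G₂-structure $C^4$-close to $\phi$ admits an instanton with Fubini–Study singularities along a nearby $C^{1,\beta}$ curve.*

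### The idea

Gutwein and Wang [GW] treat point singularities in dimension six. They move the singular point by diffeomorphisms that keep the geometric structure standard at that point. They show that the resulting modes $i_vF_A$ remove obstructions which are present when the point is fixed.

We do this along a curve, where there are infinitely many obstructions. In related problems [Ta, Do], moving a singular curve loses derivatives. Here it does not. The critical modes solve the Euclidean div–curl system on $S^1\times\mathbb R^2$, and the classical Schauder estimate gives the curve exactly the regularity that the nonlinear equation needs.

## 2. The equation with a moving singular set

Call $(\phi,A)$ a **normalised pair** if (1) holds in smooth tubular coordinates in which $\phi=\phi_0$ along $\gamma$, and the metric on each slice $\{t=\text{const}\}$ is Euclidean up to $O(r^2)$. Fermi coordinates built from an $SU(3)$-frame have the last two properties. We do not require $A$ to be an instanton.

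Fix $0<\beta<\min\{\epsilon,1/4\}$ and a small radius $\rho$. Let $\chi(r)$ be a cutoff supported in $\{r<\rho\}$ and equal to $1$ near $\gamma$. Extend $r$ to a positive function on $Y\setminus\gamma$, constant outside the tubes.

Let $C^{k,\beta}_\mu$ and $C^k_\mu$ be the spaces of sections that are $O(r^\mu)$ in the scale-invariant $C^{k,\beta}$ or $C^k$ norms on balls of radius $r/2$. For sections $u=(\xi,a)$ of $(\Lambda^0\oplus\Lambda^1)\otimes\mathfrak g$, where $\mathfrak g$ is the adjoint bundle, put
$$\mathcal X=C^{1,\beta}(\gamma,\mathbb C^3)\oplus C^{1,\beta}_{\beta-1},\qquad \mathcal Y=C^{0,\beta}_{\beta-2},$$
$$L_A(\xi,a)=\big(d_A^*a,\ d_A\xi+*(d_Aa\wedge\psi)\big).$$

Let $\mathcal A$ be the Banach algebra of $C^1$ functions on $Y\setminus\gamma$ with $\sup|h|+\sup r^{1-\beta}|\nabla h|<\infty$. Its elements extend continuously over $\gamma$ and multiply $\mathcal Y$ into itself. Those vanishing on $\gamma$ form $C^1_\beta$.

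### The diffeomorphisms

Let $\mathfrak{su}(3)^\perp\subset\mathfrak{gl}(7,\mathbb R)$ be the orthogonal complement. Consider
$$\mathfrak{su}(3)^\perp\times\mathbb R\to\Lambda^4\times\mathbb R^7,\qquad(\zeta,c)\mapsto\big(e^c(e^{-\zeta})^*\psi_0,\ e^\zeta\partial_t\big).$$
Both sides have dimension 42. The derivative at $0$ is injective, because an element of $\mathbb R\oplus\mathfrak g_2$ that annihilates $\partial_t$ lies in $\mathfrak{su}(3)$.

Hence there is a smooth function $R(\Psi,e)\in\exp\mathfrak{su}(3)^\perp$, defined for $\Psi$ near $\psi_0$ and small $e\in\mathbb C^3$, with
$$R(\psi_0,0)=1,\qquad R\,\partial_t=\partial_t+e,\qquad R^*\Psi\in\mathbb R_+\psi_0 .$$
Its derivative $m(e)$ at $(\psi_0,0)$ in the direction $e$ lies in $\mathfrak g_2\cap\mathfrak{su}(3)^\perp$ and satisfies $m(e)\partial_t=e$.

We extend functions from $\gamma$ by mollifying at scale $r$; compare the mode-dependent diffeomorphisms of [Pa]. For an even bump function $\kappa$ of integral one, set
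$$Mh(t,z)=\int h(t-rs)\,\kappa(s)\,ds .$$
For $h\in C^{0,\beta}$ and $v\in C^{1,\beta}$, the usual mollifier estimates give
$$\begin{gathered}Mh=h+O(r^\beta),\qquad\nabla^kMh=O(r^{\beta-k})\quad(k\ge1),\\ Mv=v+O(r^{1+\beta}),\qquad\partial_tMv=M\dot v,\qquad\nabla^k\nabla_zMv=O(r^{\beta-k})\quad(k\ge0).\end{gathered}\tag{2}$$

Given a small $v\in C^{1,\beta}(\gamma,\mathbb C^3)$ and a 4-form $\Psi$ near $\psi$, put $R_{v,\Psi}(t)=R(\Psi(t,v(t)),\dot v(t))$ and
$$f_{v,\Psi}(t,z)=(t,z)+\chi\cdot\big(Mv+M(R_{v,\Psi}-1)\,z\big).$$
Here $\mathbb C^3$ is regarded as a subspace of $\mathbb R^7$.

By (2), $f=f_{v,\Psi}$ is a $C^1$ diffeomorphism of $Y$, smooth off $\gamma$. Moreover $Df\in\mathcal A$, and $Df=R_{v,\Psi}$ along $\gamma$. Therefore
$$f^*\Psi\in\mathcal A,\qquad f^*\Psi\in\mathbb R_+\psi_0\ \text{ along }\gamma.\tag{3}$$
If $v$ and $\Psi$ are smooth, so is $f$, because $Mh$ is even in $r$.

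The derivative of $v\mapsto f_{v,\psi}$ at $0$ is the vector field
$$X_v=X^0_v+\chi\, M(nv)\,z,\qquad X_v^0=\chi\cdot\big(Mv+m(M\dot v)\,z\big).$$
Here $n(t):\mathbb C^3\to\mathfrak{su}(3)^\perp$ is linear and smooth in $t$, and it vanishes in the flat model.

### The equation

Define
$$\mathcal F(v,\xi,a;\Psi)=\Big(d_A^*a-\langle dX_v^\flat,F_A\rangle,\ \ d_{A+a}\xi+*(F_{A+a}\wedge f_{v,\Psi}^*\Psi)\Big),$$
where all metric operations use $\phi$. Its derivative in $(v,u)$ at $(0;\psi)$ is the **extended linearisation**
$$\mathbb L(v,u)=L_Au+B_Av,\qquad B_Av=\big(-\langle dX_v^\flat,F_A\rangle,\ *(F_A\wedge\operatorname{Lie}_{X_v}\psi)\big).$$
Write $L_0,B_0$ for these operators in the flat model.

Suppose that $\phi$ is torsion-free and $A$ is an instanton on $\{r<\rho\}$. Then $d_A^*F_A=0$, which gives $d_A^*(i_XF_A)=\langle dX^\flat,F_A\rangle$. The Lie derivative of $F_A\wedge\psi=0$ gives $d_A(i_XF_A)\wedge\psi=-F_A\wedge\operatorname{Lie}_X\psi$. So in this case
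$$B_Av=-L_A(0,i_{X_v}F_A).\tag{4}$$

**Lemma 1.** *We have $\|B_0v\|_{\mathcal Y}\le C\|v\|_{C^{1,\beta}}$ and $\|(B_A-B_0)v\|_{\mathcal Y}\le C\|v\|_{C^1}$. Near $(0;\psi)$, the map $\mathcal F:\mathcal X\times C^4\to\mathcal Y$ is $C^2$ with bounded derivatives. It is smooth when $\Psi$ ranges over a smooth finite-dimensional family of smooth forms.*

*Proof.* We have $DX_v^0\in\mathcal A$, and along $\gamma$ it equals $m(\dot v)\in\mathfrak g_2\cap\mathfrak{su}(3)^\perp$. So $\operatorname{Lie}_{X^0_v}\psi_0$ and the $\mathfrak{su}(3)$-part of $d(X_v^0)^\flat$ lie in $C^1_\beta$. This proves the first bound.

Next, $|DX_v|+r|D^2X_v|\le C\|v\|_{C^1}$. Replacing $F_A$, the inner product and the Hodge star in $B_Av$ by their model versions therefore costs $C\|v\|_{C^1}$ in $C^1_{\epsilon-2}\subset\mathcal Y$. What remains is the pairing of $F_0$ with the two forms
$$\operatorname{Lie}_{X_v}\psi-\operatorname{Lie}_{X^0_v}\psi_0,\qquad d\big(g(X_v,\cdot)-g_0(X_v^0,\cdot)\big).$$
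Both have Lipschitz norm at most $C\|v\|_{C^1}$. Along $\gamma$ the first is a multiple of $\psi_0$, by differentiating (3). The second is orthogonal to $\mathfrak{su}(3)$ there, by the slice condition and because $nv\perp\mathfrak{su}(3)$. So the pairings are bounded in $C^1_{-1}$, which proves the second bound.

By (1) and $F_0\wedge\psi_0=0$, the map $\Theta\mapsto *(F_A\wedge\Theta)$ is bounded and linear from $\{\Theta\in\mathcal A:\Theta\in\mathbb R\psi_0\text{ along }\gamma\}$ to $\mathcal Y$. The map $(v,\Psi)\mapsto f^*\Psi$ takes values in this closed subspace by (3). It is built from products and compositions in algebras whose norms involve at most one derivative, so it has the stated regularity. The other terms of $\mathcal F$ are bounded multilinear expressions in $v,\xi,a$ and $f^*\Psi$. ∎

**Lemma 2.** *Let $\Psi$ be smooth, closed and close to $\psi$. If $(v,\xi,a)$ is a small zero of $\mathcal F(\cdot\,;\Psi)$, then $f_*(A+a)$ is an instanton for $\Psi$ with Fubini–Study singularities along $f(\gamma)$.*

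*Proof.* Off $\gamma$, the equation for $u=(\xi,a)$ is semilinear elliptic with smooth coefficients. By (1), (2) and rescaled Schauder estimates, $\nabla^ku=O(r^{\beta-1-k})$ for all $k$.

The Bianchi identity and $d\Psi=0$ give $d_{A+a}^*d_{A+a}\xi=0$. Integrating by parts, with boundary terms $O(r^{2\beta+2})$, gives $d_{A+a}\xi=0$. Hence $F_{A+a}\wedge f^*\Psi=0$. By (3), $f$ provides the required coordinates. ∎

## 3. The flat model

On $S^1\times(\mathbb C^3\setminus0)$, the operator $L_0$ is the Dirac operator twisted by $A_0$. Write $c(\cdot)$ for Clifford multiplication, $I=c(dt)$ and $J=c(dr)$. Identifying fibres by radial parallel transport,
$$L_0=I\partial_t+J(\partial_r-P/r),$$
where $P$ is self-adjoint and elliptic on $S^5$, and
$$I^2=J^2=-1,\quad IJ=-JI,\quad IP=PI,\quad JP+PJ=-5J.$$

We use the following result of Wang [W2, Corollary 1.11], whose operator is our $P+1$.

> The only eigenvalues of $P$ in $(-2-2\sqrt2,\ 2\sqrt2-3)$ are $-3$ and $-2$, each of multiplicity six.

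Let $K=\ker(P+2)$, so that $JK=\ker(P+3)$. Call a section *low* if its restriction to every sphere lies in $K\oplus JK$, and *high* if every such restriction is orthogonal to $K\oplus JK$. The two projections commute with $L_0$ and are bounded on our spaces.

The computation behind (4) shows that $L_0(0,i_XF_0)=0$ when $X$ is a translation or lies in $\mathfrak g_2\cap\mathfrak{su}(3)^\perp$. In particular,
$$(0,i_eF_0)=r^{-2}k_e,\qquad k_e\in K,\quad e\in\mathbb C^3 .$$
The map $e\mapsto k_e$ is nonzero and $SU(3)$-equivariant. It is therefore an isomorphism $\mathbb C^3\to K$, as in [W3, GW].

Put $\iota_v=(0,i_{X_v^0}F_0)$. Then $L_0(u-\iota_v)=L_0u+B_0v$. The section $u-\iota_v$ determines $(v,u)\in\mathcal X$, since $v$ can be read off from its $r^{-2}$ term.

**Proposition 3.** *There is a linear operator $G$, defined on sections $h\in C^{0,\beta}_{\beta-2}$ supported in $\{r\le3\rho\}$, with the following properties.*

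1. *$L_0Gh=h$, and $Gh=u-\iota_v$ with $\|(v,u)\|_{\mathcal X(r\le3\rho)}\le C\|h\|_{\mathcal Y}$.*
2. *$\langle Gh,h'\rangle_{L^2}=\langle h,Gh'\rangle_{L^2}$.*
3. *If $(v,u)\in\mathcal X$ and $u$ is supported in $\{r\le\rho\}$, then $\|(v,u)\|_{\mathcal X}\le C\|L_0u+B_0v\|_{\mathcal Y}$.*

*Proof.* Normalise $\|h\|_{\mathcal Y}=1$, and treat the high and low parts of $h$ separately.

**High part.** Let $\nu=2\sqrt2-1>7/4$. Every high eigenvalue $\lambda$ satisfies $|\lambda+2|\ge\nu$. For a compactly supported function $y=r^{-2}\tilde y$ on $(0,\infty)$,
$$\int|y'-\lambda y/r|^2r^5dr=\int|\tilde y'|^2r\,dr+(\lambda+2)^2\int|y/r|^2r^5dr.$$
The two summands of $L_0$ are symmetric and anticommute. Hence $\|L_0w\|_{L^2}\ge\nu\|w/r\|_{L^2}$ for compactly supported high $w$.

Apply this to $\theta w$, where $\theta(t,r)>0$ is locally Lipschitz with $|d\theta|\le s\theta/r$ and $s<\nu$. We get the Agmon-type estimate
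$$(\nu-s)\|\theta w/r\|_{L^2}\le\|\theta L_0w\|_{L^2}.\tag{5}$$
For bounded $\theta$, dyadic cutoffs in $r$ extend (5) to all high $w\in H^1_{\rm loc}$ with $w/r\in L^2$.

Taking $\theta=r$ shows that $rL_0\eta\mapsto\langle h,\eta\rangle$, for high test sections $\eta$, is an $L^2$-bounded functional. The Riesz theorem gives a high solution of $L_0w=h$ with $w/r\in L^2$, and it is unique by (5). Taking $\theta=\min(r,N)$ and letting $N\to\infty$ shows that $w\in L^2$.

Fix $(t_0,r_0)$ with $r_0\le5\rho$. Let $\tau=\operatorname{dist}(t,t_0)$ and
$$\theta=\Big(\frac{2r_0r}{\tau^2+r^2+r_0^2}\Big)^{7/4}.$$
This is $(\cosh d)^{-7/4}$, where $d$ is the distance to $(t_0,r_0)$ in the hyperbolic metric $(dt^2+dr^2)/r^2$. So (5) applies with $s=7/4$ and gives
$$\|\theta w/r\|^2_{L^2}\le C\int_0^\infty\!\!\int_0^\infty\theta^2r^{2\beta+1}\,dr\,d\tau=Cr_0^{2\beta+3}.$$
The integral converges because $\beta<1/4$.

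The mean of $|w|^2$ over a ball of radius $r_0/2$ centred above $(t_0,r_0)$ is therefore at most $Cr_0^{2\beta-2}$. Interior estimates give $|w|\le Cr^{\beta-1}$.

**Low part.** Write $h=r^{-2}(Ih_1+Jh_2)$ and $w=r^{-2}(p+IJq)$, where $h_1,h_2,p,q$ are $K$-valued functions of $(t,r)$. The equation $L_0w=h$ becomes
$$p_t+q_r+q/r=h_1,\qquad p_r-q_t=h_2.\tag{6}$$
Regard $r$ as the radius in $\mathbb R^2$, and put $W=p\,dt+q\,dr$ on $S^1\times\mathbb R^2$. Then (6) says
$$\operatorname{div}W=h_1,\qquad dW=h_2\,dr\wedge dt.$$

Since $h_i\in C^{0,\beta}_\beta$, both right sides are $C^{0,\beta}$ across the axis and vanish on it. The second is weakly closed. Let $\Gamma$ be convolution with the fundamental solution of $-(dd^*+d^*d)$ on $S^1\times\mathbb R^2$. Then
$$W=d\Gamma h_1-d^*\Gamma(h_2\,dr\wedge dt)$$
is a solution. It is $O(2)$-invariant, so it has the form $p\,dt+q\,dr$. It is $O(1/r)$ at infinity, and bounded in $C^{1,\beta}$ by the Schauder estimate.

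Define $v\in C^{1,\beta}$ by $p(t,0)=-k_{v(t)}$. By invariance, and because $\operatorname{div}W=0$ on the axis,
$$p=-k_v+O(r^{1+\beta}),\qquad q=\tfrac r2k_{\dot v}+O(r^{1+\beta}).\tag{7}$$

We claim that
$$(0,i_{m(e)z}F_0)=-\tfrac12r^{-1}IJk_e.\tag{8}$$
The linear vector field $m(e)$ equals $te+m(e)z$, so $t\,r^{-2}k_e+(0,i_{m(e)z}F_0)$ lies in $\ker L_0$ on $\mathbb R\times(\mathbb C^3\setminus0)$. By (6), so does $r^{-2}(tk_e-\frac r2IJk_e)$. Their difference is independent of $t$ and homogeneous of degree $-1$. It vanishes because $-1$ is not an eigenvalue of $P$, which proves (8).

Equations (2), (7) and (8) now give $|w+\iota_v|\le Cr^{\beta-1}$.

**Conclusion.** Let $Gh$ be the sum of the two solutions, and put $u=Gh+\iota_v$. Then $|u|\le Cr^{\beta-1}$ and $L_0u=h-B_0v$. Lemma 1 and rescaled Schauder estimates give property 1.

Green's formula holds for sections that are $O(r^{-2})$ at the axis, because the boundary terms are $O(r)$. There is no contribution from infinity, because $r^{-1/2}Gh\in L^2(r>1)$. This gives property 2.

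Finally, let $w=u-\iota_v$ be as in property 3. Then $\langle GL_0w,h\rangle=\langle L_0w,Gh\rangle=\langle w,h\rangle$ for all $h$. So $GL_0w=w$ on $\{r<3\rho\}$, and property 3 follows from property 1. ∎

## 4. Proof of Theorem C

**Lemma 4.** *Let $L$ be a first-order elliptic operator with smooth coefficients on $Y\setminus\gamma$. Assume that $L-L_0=b_1\nabla+b_0$ near $\gamma$, with $b_1\in C^1_\epsilon$ and $b_0\in C^1_{\epsilon-1}$. Let $B$ be $B_0$ or $B_A$. Then, for some $\rho_1>0$,*
$$\|(v,u)\|_{\mathcal X}\le C\Big(\|Lu+Bv\|_{\mathcal Y}+\|v\|_{C^0}+\sup_{r\ge\rho_1/4}|u|\Big).\tag{9}$$

*Proof.* By Lemma 1 and interpolation, it suffices to treat $B_0$. Let $\chi_1$ be a rescaled cutoff, equal to $1$ on $\{r\le\rho_1\}$ and supported in $\{r\le2\rho_1\}$. Apply Proposition 3(3) to $(v,\chi_1u)$, and write
$$L_0(\chi_1u)+B_0v=\chi_1(Lu+B_0v)+(L_0-L)(\chi_1u)+[L,\chi_1]u+(1-\chi_1)B_0v.$$
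The second term has norm at most $C\rho_1^\epsilon\|\chi_1u\|$, and is absorbed when $\rho_1$ is small. Away from $\gamma$ the operator $M$ is smoothing, so $B_0v$ is controlled there by $\|v\|_{C^0}$. Interior Schauder estimates bound the commutator and $(1-\chi_1)u$ by the right side of (9). ∎

Thus each such operator $L+B$ has closed range and finite-dimensional kernel. The index of such operators is invariant under homotopies and compact perturbations.

Cut off $(\phi,A)$ so that it equals $(\phi_0,A_0)$ on $\{r\le3\rho\}$. Let $L'$ be the formally self-adjoint part of the resulting operator, with respect to the resulting metric. For small $\rho$, the segment from $L_A$ to $L'$ consists of operators as in Lemma 4. Also, $B_A-B_0$ is compact by Lemma 1. So it suffices to show that $L'+B_0$ has index zero.

This operator is $L':\mathcal D\to\mathcal Y$, where $\mathcal D=\{u-\iota_v:(v,u)\in\mathcal X\}$. By Green's formula, the $L^2$ pairing embeds its kernel in the annihilator of its range. We show that this embedding is onto.

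Let $\lambda\in\mathcal Y^*$ annihilate the range. By elliptic regularity there is a smooth $w$ on $Y\setminus\gamma$ with $L'w=0$ and $\lambda(h)=\langle w,h\rangle$ for all test sections $h$. The same formula holds for every $h\in\mathcal Y$ supported away from $\gamma$. Indeed, an interior parametrix writes such an $h$ as $L'u$ plus a test section, with $u$ supported away from $\gamma$.

Choose $\chi_2$ equal to $1$ on $\{r\le2\rho\}$ and supported in $\{r<3\rho\}$. If $h\in\mathcal Y$ is supported in $\{r\le\rho\}$, then $\chi_2Gh\in\mathcal D$ and $L'(\chi_2Gh)=h+c(d\chi_2)Gh$. By the symmetry of $G$,
$$\lambda(h)=-\langle w,c(d\chi_2)Gh\rangle=\langle G(c(d\chi_2)w),h\rangle .$$
Hence $w=G(c(d\chi_2)w)$ near $\gamma$. It follows that $w\in\mathcal D$, and that $\lambda=\langle w,\cdot\rangle$ on all of $\mathcal Y$. So the index is zero.

The last assertion of Theorem C follows from the implicit function theorem and Lemmas 1 and 2. ∎

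## 5. Building blocks

Let $(Z,\Sigma,\mathcal E,S)$ be one side of the data in Theorem B. The manifold $V=Z\setminus\Sigma$ has an asymptotically cylindrical Calabi–Yau metric [HHN]. We use two known theorems.

- **[JW, Theorem 1.1].** Since $\mathcal E|_\Sigma$ is $\mu$-stable, $\mathcal E|_{V\setminus S}$ has a projectively Hermitian Yang–Mills metric $H$ with curvature in $L^2_{\rm loc}(V)$. It converges exponentially, with all derivatives, to such a metric on $\mathcal E|_\Sigma$.
- **[JSW, Theorem 1.2], applied to $\mathcal E_0$.** Consider a Hermitian Yang–Mills metric on $\mathcal E_0$ with $L^2$ curvature, over a ball with Kähler form $\omega_0+O(r^2)$. Its $SO(3)$-connection satisfies (1) in a suitable gauge.

At each point of $S$, take Kähler normal coordinates in which the holomorphic volume form is standard at $0$. The sheaf $\mathcal E_0$ does not depend on the coordinates, because two coordinate systems differ by a matrix in $GL_3(\mathcal O)$. Locally, rescale $H$ conformally so that its determinant is flat; it is then Hermitian Yang–Mills.

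The two theorems show that the $SO(3)$-connection $A$ of $H$, pulled back to $S^1\times V$, is a G₂-instanton and forms a normalised pair along $S^1\times S$.

**Lemma 5.** *Near $S$, the metric $H$ and the quotient metric $H_0$ induce uniformly equivalent norms on $\mathcal End\,\mathcal E$.*

*Proof.* Rescale both metrics to have the same flat determinant, and let $\varphi=\log\operatorname{tr}(H_0^{-1}H)$. On any Kähler manifold,
$$\operatorname{div}\nabla\varphi\ge-C\big(|\Lambda F_H|_H+|\Lambda F_{H_0}|_{H_0}\big)$$
by [Si, Lemma 3.1]. Apply this first on a disc
$$D_z=\{z+\zeta e:\zeta\in\mathbb C,\ |\zeta|\le\rho\},$$
where $e$ is a unit vector Hermitian-orthogonal to $z$. Both curvatures are $O(|z|^{-2})$ on $D_z$, and $\varphi$ is bounded on $\partial D_z$ uniformly in $z$. So $\varphi(z)\le C|z|^{-2}$.

On the punctured ball, the same inequality gives $\operatorname{div}\nabla\varphi\ge-C$. The Green function has order $r^{-4}$ and serves as a barrier, so $\varphi$ is bounded above. Since the determinants agree, the metrics are equivalent. ∎

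On the limiting cylinder $\mathbb R_\ell\times T^2\times\Sigma$, the linearised operator is $c(d\ell)(\partial_\ell+D_\infty)$, with $D_\infty$ self-adjoint and elliptic. Since $A_\infty$ is irreducible, $\ker D_\infty=\mathcal H$, as in [SW]. Bounded solutions on the cylinder are therefore constant elements of $\mathcal H$. Bounded solutions on the end of $S^1\times V$ converge exponentially to elements of $\mathcal H$ [LM].

**Proposition 6.** *Let $L_Aw=0$ on $S^1\times(V\setminus S)$. Assume that $w=O(r^{-2})$ near $S^1\times S$, and that $w$ is bounded on the end, with limit $w_\infty\in\mathcal H$. Then there is a class $\mathbf e\in\operatorname{Ext}^1_Z(\mathcal E,\mathcal E)$ which restricts to $w_\infty$, and which vanishes only if $w=0$.*

*Proof.* **Step 1: reduction to $V$.** Write $L_A=I\partial_t+D$, where $D$ is symmetric and anticommutes with $I$. A Fourier component $w_k$ of frequency $k\ne0$ decays exponentially. It satisfies $Dw_k=-ikIw_k$, and so $D^2w_k=-k^2w_k$. Both $w_k$ and $Dw_k$ are $O(r^{-2})$, so Green's formula gives $\|Dw_k\|^2=-k^2\|w_k\|^2$. Hence $w_k=0$.

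Thus $w=(\xi_1,\xi_2\,dt+a)$ is pulled back from $V$. In the Weitzenböck formula for $L_A^2$, the curvature term involves only $a$. So $\nabla_A^*\nabla_A\xi_i=0$, and $|\xi_i|$ is subharmonic. It is $o(r^{-4})$ at $S$ and tends to zero at infinity, so it vanishes.

The remaining equations say that $\alpha=a^{0,1}$ satisfies $\bar\partial\alpha=0$ and $\bar\partial^*\alpha=0$.

**Step 2: extension across $\Sigma$.** Let $\pi:Z\to\mathbb P^1$ be the fibration, and let $\Delta$ be a small disc about $\pi(\Sigma)$. On the fibres $\Sigma_b$ over $\Delta$, the groups $H^0$ and $H^2$ of $\mathcal End_0\,\mathcal E$ vanish.

So $\mathcal R=R^1\pi_*\mathcal End_0\,\mathcal E$ is a vector bundle on $\Delta$ with fibres $H^1(\Sigma_b,\mathcal End_0\,\mathcal E)$. By the Leray spectral sequence,
$$H^1(\pi^{-1}U,\mathcal End_0\,\mathcal E)=H^0(U,\mathcal R)\qquad\text{for open }U\subset\Delta .$$
The section $b\mapsto[\alpha|_{\Sigma_b}]$ over the punctured disc tends to $[w_\infty^{0,1}]$, so it extends holomorphically. By Mayer–Vietoris, $[\alpha]$ extends to a class $\mathbf e'\in H^1(Z\setminus S,\mathcal End_0\,\mathcal E)$ that restricts to $w_\infty$.

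**Step 3: extension across $S$.** Work on a punctured ball $B^*$ about a point of $S$. Let $s_1,s_2,s_3$ be the standard generators of $\mathcal E_0$. We claim that each $\alpha s_i$ is $\bar\partial$-exact.

Lift $\alpha s_i$ to a $\mathbb C^3$-valued form $\vartheta$ with $\sum\bar z_j\vartheta_j=0$. By Lemma 5, $\vartheta=O(r^{-2})$. We have $\bar\partial\vartheta=\eta\,z$, where
$$\eta=-r^{-2}\sum d\bar z_j\wedge\vartheta_j=O(r^{-4}),\qquad\bar\partial\eta=0.$$
The class of $\eta$ in $H^2(B^*,\mathcal O)$ is determined by the residues
$$\int_{|z|=r}Q\,\eta\wedge dz_1\wedge dz_2\wedge dz_3,$$
where $Q$ ranges over holomorphic polynomials. These are independent of $r$ and are $O(r)$, so they vanish.

Hence $\eta=\bar\partial\eta'$. The form $\vartheta-\eta'z$ is closed, and it is exact because $H^1(B^*,\mathcal O)=0$. This proves the claim.

Let $0\to\mathcal E\to\mathcal G\to\mathcal E\to0$ be the extension on $Z\setminus S$ defined by $\mathbf e'$. The claim says that the generators $s_i$ lift to $\mathcal G$. Since $\mathcal E$ is reflexive, the direct image of this sequence is an extension of $\mathcal E$ by $\mathcal E$ on $Z$. Let $\mathbf e$ be its class.

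**Step 4: injectivity.** Suppose that $\mathbf e=0$. Then $w_\infty=0$, so $\alpha$ decays exponentially. Also $\alpha=\bar\partial\sigma$ for a smooth trace-free endomorphism $\sigma$ on $V\setminus S$.

Since $\mathcal E|_\Sigma$ is simple, $\|\sigma\|_{L^2(\Sigma_b)}\le C\|\alpha\|_{L^2(\Sigma_b)}$ uniformly near infinity. So $\sigma\in L^2$ on the end.

Near a point of $S$, put $\sigma_{ij}=\det(z,\sigma s_i,s_j)$. By Lemma 5,
$$|(\sigma_{ij})|\asymp r|\sigma|,\qquad\bar\partial\sigma_{ij}=O(1/r).$$
The Cauchy–Pompeiu formula on $D_z$ gives $\sigma_{ij}(z)=O(1/|z|)$. Thus $\sigma=O(r^{-2})$.

We may therefore integrate by parts, and obtain $\|\alpha\|^2=\langle\sigma,\bar\partial^*\alpha\rangle=0$. ∎

## 6. Proof of Theorem B

The manifold $Y_T$ is glued from truncations of $S^1\times V_\pm$ along a neck $[0,2T]\times T^2\times\Sigma$. Put $d(\ell)=\min(\ell,2T-\ell)$ on the neck.

Cutting off in the middle of the neck gives the usual approximate G₂-structure $\tilde\phi_T$. By hypothesis 2, it also gives a connection $A_T$. These form a normalised pair along $\gamma=S^1\times(S_+\sqcup S_-)$.

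For some $\delta>0$, they differ from the cylindrical data by $O(e^{-\delta d})$, with all derivatives. Moreover
$$\|\mathcal F_T(0;\tilde\psi_T)\|_{\mathcal Y}\le Ce^{-\delta T},\qquad\|\phi_T-\tilde\phi_T\|_{C^k}\le C_ke^{-\delta T}.\tag{10}$$
The second estimate is due to Kovalev [Ko] for $k=0$ and to Langlais [La, §2.3] for all $k$.

The data near $\gamma$ do not depend on $T$, and elsewhere the geometry is uniformly bounded. So the constants in Lemmas 1 and 4 are independent of $T$.

### The linear estimate

We claim that $\|x\|_{\mathcal X}\le CT\|\mathbb L_Tx\|_{\mathcal Y}$ for large $T$. If not, there are $T_n\to\infty$ and $x_n=(v_n,u_n)$ with
$$\|x_n\|=1,\qquad T_n\|\mathbb L_{T_n}x_n\|\to0 .$$
Pass to a subsequence so that $v_n\to v$ in $C^1$ and $u_n\to u_\pm$ in $C^1_{\rm loc}$ on $S^1\times(V_\pm\setminus S_\pm)$. By (4), the sections $w_\pm=u_\pm-(0,i_{X_v}F_{A_\pm})$ satisfy the hypotheses of Proposition 6.

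Let $\bar u_n(\ell)\in\mathcal H$ be the $L^2$ projection of $u_n$ on the cross-section at $\ell$. Projecting the equation gives
$$|\bar u_n'(\ell)|\le C\big(\|\mathbb L_{T_n}x_n\|+e^{-\delta d(\ell)}\big).$$
So the oscillation of $\bar u_n$ on $\{d\ge d_0\}$ is at most $o(1)+Ce^{-\delta d_0}$. It follows that $w_+$ and $w_-$ have the same limit.

Hypothesis 3 and Proposition 6 now give $w_\pm=0$. The $r^{-2}$ term gives $v=0$, and so $u_\pm=0$. The oscillation bound then shows that $\bar u_n\to0$ uniformly.

By (9), there are points at a fixed positive distance or more from $\gamma$ where $|u_n|$ is bounded below. Since $u_\pm=0$, these points lie in the neck and satisfy $d\to\infty$. Translating and taking a limit gives a nonzero bounded solution on the cylinder whose projection to $\mathcal H$ vanishes. This is impossible, which proves the claim.

### Existence

By Theorem C and the claim, $\mathbb L_T$ is invertible and $\|\mathbb L_T^{-1}\|\le CT$. By Lemma 1 and (10), there are $c_1,c_2>0$ with the following property. If $T$ is large and $\|\Psi-\tilde\psi_T\|_{C^4}<c_2T^{-2}$, then
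$$x\mapsto x-\mathbb L_T^{-1}\mathcal F_T(x;\Psi)$$
is a $\frac12$-contraction of the ball of radius $c_1/T$, and its fixed point $x=(v,u)$ has norm at most $c_1/(4T)$.

By (10), this open set of forms contains $\psi_T$. For every smooth closed $\Psi$ in it, Lemma 2 gives the required instanton.

### Smoothness of the circles

We use the parameter trick of [An]. Let $\tau_s$ be the flow of $\chi_3(r)\partial_t$, where $\chi_3$ is a cutoff equal to $1$ on $\{r\le4\rho\}$. It lifts to the bundle and preserves $A_T$. It also preserves $\tilde\phi_T$ on $\{r\le4\rho\}$.

Define $\mathcal F^s$ using $\tau_s^*\tilde\phi_T$. The construction of $f$ commutes with translation in $t$, so
$$\mathcal F^s(\tau_s^*x';\tau_s^*\Psi)=\tau_s^*\mathcal F_T(x';\Psi).$$
The map $(s,x')\mapsto\mathcal F^s(x';\tau_s^*\Psi)$ is smooth, and its $x'$-derivative at $(0,x)$ is invertible. So it has a smooth curve of zeros $x(s)$ through $x$.

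For small $s$, the element $\tau_{-s}^*x(s)$ is a zero of $\mathcal F_T(\cdot\,;\Psi)$ in the contraction ball. It therefore equals $x$. Thus $s\mapsto v(\cdot+s)$ is smooth as a map into $C^{1,\beta}$. Hence $v$ is smooth, and so is $f$. ∎

## 7. Proof of Theorem A

We match a del Pezzo threefold of degree one with a quadric threefold. The bundles on the K3 surface will be rigid, as in [Wa2]. Since the structure group is $SO(3)$, their first Chern classes need only agree modulo 2.

### The K3 surface

Let $e_1,f_1,e_2,f_2$ be standard bases of two orthogonal hyperbolic planes in the K3 lattice. Put
$$h_+=e_1+f_1,\qquad h_-=e_1-f_1+2e_2+2f_2 .$$
These classes are primitive, and
$$h_+^2=2,\qquad h_-^2=6,\qquad h_+\cdot h_-=0,\qquad h_+\equiv h_-\pmod2.$$

Choose a real class $k_0\perp h_\pm$ with $k_0^2=1$. Take it generic, so that every lattice vector orthogonal to $k_0$ lies in $\mathbb Qh_++\mathbb Qh_-$. By surjectivity of the period map and Yau's theorem, there is a hyperkähler K3 surface $\Sigma$ with
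$$[\omega_1]=h_+/\sqrt2,\qquad[\omega_2]=h_-/\sqrt6,\qquad[\omega_3]=k_0 .$$
Let $\Sigma_+$ and $\Sigma_-$ be the complex structures with Kähler forms $\omega_1$ and $\omega_2$. Then $\operatorname{Pic}\Sigma_\pm=\mathbb Zh_\pm$.

By [SD], $\Sigma_+$ is a double plane branched over a smooth sextic $\{g_6=0\}$, and $\Sigma_-$ is the intersection of a quadric $W_-$ and a cubic in $\mathbb P^4$. The quadric is smooth. Otherwise it would contain a plane, and $\Sigma_-$ would contain a curve of degree at most 3, whereas every degree is a multiple of 6.

### The building blocks

Let
$$W_+=\{y_3^2=y_2^3+g_6(x_0,x_1,x_2)\}\subset\mathbb P(1,1,1,2,3).$$
This is a smooth Fano threefold with $-K=\mathcal O(2)$, and $\Sigma_+=\{y_2=0\}$ is an anticanonical divisor.

Both systems $|-K_{W_\pm}|$ are base point free. Blow up the base curve of a general pencil containing $\Sigma_\pm$. This gives building blocks $Z_\pm\subset W_\pm\times\mathbb P^1$ [Ko, CHNP]. The ample class $\mathcal O(1,1)$ restricts to $h_\pm$, so the identity map of $\Sigma$ is a matching.

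### The sheaves

Define $\mathcal E_+$ on $W_+$ by
$$0\to\mathcal O(-2)\xrightarrow{(x_0,x_1,x_2)}\mathcal O(-1)^3\to\mathcal E_+\to0.\tag{11}$$
The $x_i$ vanish together only at $p=[0:0:0:1:1]$, which is not on $\Sigma_+$. They vanish transversally there, because $\mathcal O(1)$ has degree one. So $\mathcal E_+$ is reflexive with exactly one singular point, of type $\mathcal E_0$.

By Kodaira vanishing and Serre duality, $H^*(\mathcal O(-1))=0$, while $\mathcal O$ and $\mathcal O(1)$ have no higher cohomology. The $x_i$ form a basis of $H^0(\mathcal O(1))$. So (11) gives $\operatorname{Ext}^*(\mathcal E_+,\mathcal O(-1))=0$, and then
$$\operatorname{Ext}^1(\mathcal E_+,\mathcal E_+)=\operatorname{Ext}^2(\mathcal E_+,\mathcal O(-2))=H^1(\mathcal O)=0.$$

Let $\mathcal E_-$ be the spinor bundle on the quadric $W_-$. By [Ot], it has rank two and determinant $\mathcal O(-1)$, and $c_2(\mathcal E_-)$ is the class of a line. It also satisfies
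$$H^0(\mathcal E_-)=0,\qquad H^1(\mathcal E_-(k))=0\ \text{ for all }k,\qquad\operatorname{Ext}^1(\mathcal E_-,\mathcal E_-)=0 .$$

Pull both sheaves back to $Z_\pm$. The blown-up curves are smooth and avoid $p$, so the Ext groups do not change. Hypotheses 1 and 3 of Theorem B therefore hold.

### The connections at infinity

The restrictions to $\Sigma_\pm$ have $c_1=-h_\pm$. Their second Chern numbers are $2$ and $3$ respectively. In both cases $4c_2-c_1^2=6$.

Neither restriction has a nonzero section. For $\mathcal E_+$ this follows from (11), and for $\mathcal E_-$ from the vanishing statements above. Since $\operatorname{Pic}\Sigma_\pm=\mathbb Zh_\pm$, both restrictions are $\mu$-stable.

By Donaldson's theorem they define $SO(3)$-connections $A_{\infty,\pm}$, anti-self-dual for the same metric on $\Sigma$. Both have $p_1=-6$. They have the same $w_2$, because $h_+\equiv h_-\pmod 2$.

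We may therefore lift $A_{\infty,-}$ to a $U(2)$-connection with $c_1=-h_+$ and harmonic determinant curvature. This lift is Hermitian Yang–Mills on $\Sigma_+$. It defines a polystable bundle $\mathcal E'$ with the Chern classes of $\mathcal E_+|_{\Sigma_+}$. This bundle is stable, because its first Chern class generates the Picard group.

We finish with Mukai's uniqueness argument. Riemann–Roch gives
$$\chi(\mathcal E_+|_{\Sigma_+},\mathcal E')=8-6=2.$$
By Serre duality there is a nonzero map between the two bundles in one direction or the other. By stability it is an isomorphism. Uniqueness of the Hermitian Yang–Mills connection gives $A_{\infty,+}\cong A_{\infty,-}$, which is hypothesis 2.

Theorem B now applies with $S_+=\{p\}$ and $S_-=\emptyset$. This proves Theorem A. ∎

## References

- [An] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh A 115 (1990).
- [BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds (1994).
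- [CHNP] A. Corti, M. Haskins, J. Nordström, T. Pacini, *G₂-manifolds and associative submanifolds via semi-Fano 3-folds*, Duke Math. J. 164 (2015).
- [Do] S. Donaldson, *Deformations of multivalued harmonic functions*, Q. J. Math. 72 (2021).
- [DS] S. Donaldson, E. Segal, *Gauge theory in higher dimensions, II*, Surv. Differ. Geom. 16 (2011).
- [DT] S. Donaldson, R. Thomas, *Gauge theory in higher dimensions*, in The Geometric Universe (1998).
- [GW] D. Gutwein, Y. Wang, *The moduli space of conically singular instantons over an SU(3)-manifold*, arXiv:2604.06057.
- [HHN] M. Haskins, H.-J. Hein, J. Nordström, *Asymptotically cylindrical Calabi–Yau manifolds*, J. Differential Geom. 101 (2015).
- [JSW] A. Jacob, H. Sá Earp, T. Walpuski, *Tangent cones of Hermitian Yang–Mills connections with isolated singularities*, Math. Res. Lett. 25 (2018).
- [JW] A. Jacob, T. Walpuski, *Hermitian Yang–Mills metrics on reflexive sheaves over asymptotically cylindrical Kähler manifolds*, arXiv:1603.07702.
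- [Ko] A. Kovalev, *Twisted connected sums and special Riemannian holonomy*, J. Reine Angew. Math. 565 (2003).
- [La] T. Langlais, *Analysis and spectral theory of neck-stretching problems*, arXiv:2301.03513.
- [LM] R. Lockhart, R. McOwen, *Elliptic differential operators on noncompact manifolds*, Ann. Scuola Norm. Sup. Pisa 12 (1985).
- [MNS] G. Menet, J. Nordström, H. Sá Earp, *Construction of G₂-instantons via twisted connected sums*, arXiv:1510.03836.
- [Ot] G. Ottaviani, *Spinor bundles on quadrics*, Trans. Amer. Math. Soc. 307 (1988).
- [Pa] G. Parker, *Gluing ℤ₂-harmonic spinors and Seiberg–Witten monopoles on 3-manifolds*, preprint (2024).
- [SD] B. Saint-Donat, *Projective models of K-3 surfaces*, Amer. J. Math. 96 (1974).
- [Si] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).
- [SW] H. Sá Earp, T. Walpuski, *G₂-instantons over twisted connected sums*, Geom. Topol. 19 (2015).
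- [Ta] R. Takahashi, *The moduli space of S¹-type zero loci for ℤ/2-harmonic spinors in dimension 3*, preprint (2015).
- [Ti] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).
- [Wa1] T. Walpuski, *G₂-instantons on generalised Kummer constructions*, Geom. Topol. 17 (2013).
- [Wa2] T. Walpuski, *G₂-instantons over twisted connected sums: an example*, Math. Res. Lett. 23 (2016).
- [W1] Y. Wang, *Deformation of singular connections I: G₂-instantons with point singularities*, arXiv:1602.05701.
- [W2] Y. Wang, *The spectrum of an operator associated with G₂-instantons with 1-dimensional singularities and Hermitian Yang–Mills connections with isolated singularities*, arXiv:1911.11979.
- [W3] Y. Wang, *Atiyah classes and the essential obstructions in deforming a singular G₂-instanton*, arXiv:2011.15042.
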